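\documentclass{amsart}
\title[Curvature and rank]{Curvature and the rank of vector bundles on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sc}{Sc}

\begin{document}

\begin{abstract}
We prove that a stably nontrivial vector bundle of bounded curvature on the round $m$-sphere has rank exponential in $m$, and that the rate tends to zero as the curvature bound grows. The same holds for Lipschitz representatives of the stable homotopy groups of the unitary groups.
\end{abstract}

\maketitle

\section{Introduction}\label{section:1}

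The generator of $\widetilde K(S^{2n})\cong\mathbb{Z}$ has two familiar representatives. Obstruction theory provides a bundle of rank $n$, which is the least possible rank, but gives no control of its geometry. Clifford algebras provide the half-spinor bundle \cite{ABS}, which has very small curvature but rank $2^{n-1}$. To compare them, let $E$ be a real or complex vector bundle with a metric connection of curvature $R$ over a Riemannian manifold. At each point, put
\[
|R|=\max\{\|R(v,w)\| : v,w \text{ orthonormal}\},
\]
where $\|\cdot\|$ is the operator norm. All spheres have radius one. The half-spinor bundle has $|R|=1/2$. The twisted Lichnerowicz argument of Gromov and Lawson \cite{GL} shows that no stably nontrivial bundle on a sphere has $|R|<1/2$ everywhere.

That argument underlies Gromov's $K$-area inequality \cite{Gromov} and Llarull's theorem \cite{Llarull}. Its estimate of the curvature term does not involve the rank, and the $K$-area is defined using bundles of all ranks at once. This leaves the following question.

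\begin{problem}\label{problem:1.1}
For $\kappa\geq 1/2$, let $N(n,\kappa)$ be the least rank of a stably nontrivial complex vector bundle on $S^{2n}$ that has a metric connection with $|R|\leq\kappa$. We have
\[
n\leq N(n,\kappa)\leq 2^{n-1}.
\]
For fixed $\kappa$, does $N(n,\kappa)$ grow exponentially with $n$?
\end{problem}

We have not seen Problem~\ref{problem:1.1} stated in print, and we know of no earlier lower bound that is better than linear in $n$ for every fixed $\kappa$. It is a metric counterpart of the algebraic rank problems, in which Koszul complexes and spinor modules are expected to be nearly the smallest objects of their kind. Buchweitz, Greuel and Schreyer \cite{BGS} conjectured an exponential bound for matrix factorizations. Walker \cite{Walker} proved one for resolutions of modules of finite length over regular local rings of characteristic other than $2$, and VandeBogert \cite{VandeBogert} proved one for differential modules in characteristic $2$. Iyengar and Walker \cite{IW} showed that the sharp bound fails for complexes in other characteristics. We do not settle any of the remaining algebraic questions here.

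We answer Problem~\ref{problem:1.1} affirmatively, for real as well as complex bundles. All logarithms are natural.

\begin{theorem}\label{theorem:1.2}
Let $E$ be a real or complex vector bundle of rank $N$ on $S^m$, $m\geq 2$, with a metric connection satisfying $|R|\leq\kappa$. If $E$ is not stably trivial, then
\[
N\geq\exp\left(\frac{m-1}{64\kappa^2}-\frac14\right).
\]
On the other hand, $\limsup_{n}\frac1n\log N(n,\kappa)$ tends to $0$ as $\kappa\to\infty$.
\end{theorem}

Thus no single subexponential growth of the rank is compatible with bounded curvature, while any exponential growth is. For instance, every metric connection on a nontrivial complex bundle of rank $n$ on $S^{2n}$ has
\[
\max|R|\geq\sqrt{\frac{2n-1}{64\log n+16}}.
\]

There is a parallel statement for the Bott maps. We call $u\colon S^m\to U(N)$ \emph{$L$-Lipschitz} if $\|u(a)-u(b)\|\leq L|a-b|$ for all $a,b\in S^m\subset\mathbb{R}^{m+1}$. We call it \emph{stably essential} if its composite with $U(N)\to U$ is not null-homotopic. We use the same terms for $O(N)$. For $L\geq1$, let $\nu(n,L)$ be the least $N$ for which there is a stably essential $L$-Lipschitz map $S^{2n-1}\to U(N)$.

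\begin{theorem}\label{theorem:1.3}
Let $m\geq1$ and $L\geq 1$. If there is a stably essential $L$-Lipschitz map from $S^m$ to $U(N)$ or to $O(N)$, then
\[
N\geq\exp\left(\frac{m}{16L^4}-\frac14\right).
\]
Moreover, the limit $a(L)=\lim_{n}\frac1n\log\nu(n,L)$ exists, and
\[
\frac{1}{8L^4}\leq a(L)\leq\log2,\qquad \lim_{L\to\infty}a(L)=0.
\]
\end{theorem}

We do not determine how fast $a(L)$ decays.

The lower bounds come from an estimate for the curvature term of the Lichnerowicz formula that improves on the usual one when $\log N$ is small compared with the dimension. The estimate also applies to closed spin manifolds in general (Proposition~\ref{proposition:3.1}) and to the Chern character on any closed oriented manifold (Proposition~\ref{proposition:3.3}).

Section~\ref{section:2} contains this estimate, which is a statement of linear algebra. Section~\ref{section:3} derives the lower bound of Theorem~\ref{theorem:1.2} as Proposition~\ref{proposition:3.2}. In Section~\ref{section:4}, we construct bundles of small rank and complete the proofs of both theorems in Proposition~\ref{proposition:4.3}.

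\section{Clifford multiplication}\label{section:2}

Let $m\geq2$. Let $S$ be a finite-dimensional complex Hilbert space with self-adjoint operators $\gamma_1,\dots,\gamma_m$ such that
\[
\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}.
\]
For $i\neq j$, put $Z_{ij}=\sqrt{-1}\,\gamma_i\gamma_j$. Each $Z_{ij}$ is a self-adjoint involution, and $Z_{ji}=-Z_{ij}$. The operators $Z_{ij}$ and $Z_{kl}$ commute if $i,j,k,l$ are distinct, whereas $Z_{ij}$ and $Z_{ik}$ anticommute if $j\neq k$. Define
\[
\theta(m,N)=2\sqrt{\frac{1+4\log N}{m-1}}.
\]
The purpose of this section is the following lemma. The triangle inequality gives it with $1$ in place of $\theta(m,N)$.

\begin{lemma}\label{lemma:2.1}
For $1\leq i<j\leq m$, let $A_{ij}$ be a Hermitian $N\times N$ matrix with $\|A_{ij}\|\leq1$. Then the operator $H=\sum_{i<j}Z_{ij}\otimes A_{ij}$ on $S\otimes\mathbb{C}^N$ satisfies
\[
\|H\|\leq\binom m2\,\theta(m,N).
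\]
\end{lemma}

The proof projects a vector onto eigenspaces of randomly chosen commuting operators $Z_{ij}$, and follows the entropy of its $\mathbb{C}^N$-component. The idea of conditioning until the entropy stops decreasing is due to Raghavendra and Tan \cite{RT}, and Brand\~ao and Harrow \cite{BH} used it to approximate quantum states by product states. In a related direction, Ostrev and Vidick \cite{OV} bound from below the dimension of approximately anticommuting observables. No background from these papers is needed below.

A density matrix is a positive semidefinite $N\times N$ matrix $\rho$ of trace $1$. Its entropy $h(\rho)=-\tr(\rho\log\rho)$ satisfies $0\leq h(\rho)\leq\log N$. We use the quantum Pinsker inequality \cite[Chapter~5]{Watrous}: if $\sigma$ and $\rho$ are density matrices and the range of $\sigma$ lies in that of $\rho$, then
\begin{equation}\label{equation:pinsker}
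\tr\sigma(\log\sigma-\log\rho)\geq\tfrac12\|\sigma-\rho\|_1^2,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. A unit vector $\varphi\in S\otimes\mathbb{C}^N$ determines a density matrix $\rho(\varphi)$ by
\[
\tr(\rho(\varphi)A)=\langle\varphi,(1\otimes A)\varphi\rangle\quad\text{for all } A.
\]
Operators on $S$ act on $S\otimes\mathbb{C}^N$ through the first factor.

\begin{proposition}\label{proposition:2.2}
Let $\varphi\in S\otimes\mathbb{C}^N$ be a unit vector and let $Z$ be a self-adjoint involution of $S$. Write
\[
\tfrac12(1\pm Z)\varphi=\sqrt{q_\pm}\,\varphi_\pm
\]
with unit vectors $\varphi_\pm$, omitting a term whenever $q_\pm=0$. Put
\[
\delta=h(\rho(\varphi))-q_+h(\rho(\varphi_+))-q_-h(\rho(\varphi_-)).
\]
Then $\delta\geq0$, and every Hermitian matrix $A$ with $\|A\|\leq1$ satisfies
\[
|\langle\varphi,(Z\otimes A)\varphi\rangle|\leq|\langle\varphi,Z\varphi\rangle|+\sqrt{2\delta}.
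\]
\end{proposition}

\begin{proof}
Write $\rho=\rho(\varphi)$ and $\rho_\pm=\rho(\varphi_\pm)$. The eigenspaces of $Z$ are orthogonal and invariant under every $1\otimes A$, so $\rho=q_+\rho_++q_-\rho_-$. By \eqref{equation:pinsker} and the Cauchy--Schwarz inequality,
\begin{align*}
\delta&=\sum_\pm q_\pm\tr\rho_\pm(\log\rho_\pm-\log\rho)\\
&\geq\frac12\sum_\pm q_\pm\|\rho_\pm-\rho\|_1^2
\geq\frac12\Bigl(\sum_\pm q_\pm\|\rho_\pm-\rho\|_1\Bigr)^2.
\end{align*}
We also have
\begin{align*}
\langle\varphi,(Z\otimes A)\varphi\rangle&=q_+\tr(\rho_+A)-q_-\tr(\rho_-A)\\
&=(q_+-q_-)\tr(\rho A)+\sum_\pm\pm q_\pm\tr((\rho_\pm-\rho)A).
\end{align*}
Here $q_+-q_-=\langle\varphi,Z\varphi\rangle$ and $|\tr(\rho A)|\leq1$. The last sum has absolute value at most $\sum_\pm q_\pm\|\rho_\pm-\rho\|_1\leq\sqrt{2\delta}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:2.1}]
Since $H$ is self-adjoint, it suffices to bound $|\langle\psi,H\psi\rangle|$ for a unit vector $\psi$. Set $A_{ji}=-A_{ij}$, so that $Z_{ji}\otimes A_{ji}=Z_{ij}\otimes A_{ij}$. Let $T=\lceil m/4\rceil$. Then $2T\leq m$.

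Choose distinct indices $i_1,j_1,\dots,i_T,j_T$ uniformly at random, and write $Z_t=Z_{i_tj_t}$ and $A_t=A_{i_tj_t}$. The involutions $Z_1,\dots,Z_T$ commute. For signs $x_1,\dots,x_t\in\{\pm1\}$, consider the orthogonal projection
\[
\Pi_{x_1,\dots,x_t}=\prod_{s=1}^t\frac{1+x_sZ_s}{2}.
\]
Given the indices, choose $(x_1,\dots,x_T)$ with probability $\|\Pi_{x_1,\dots,x_T}\psi\|^2$. The first $t$ signs then have probability $\|\Pi_{x_1,\dots,x_t}\psi\|^2$. Define
\[
\psi_0=\psi,\qquad
\psi_t=\frac{\Pi_{x_1,\dots,x_t}\psi}{\|\Pi_{x_1,\dots,x_t}\psi\|},\qquad
h_t=\mathbb{E}\,h(\rho(\psi_t)),
\]
where $\mathbb{E}$ is the expectation over indices and signs.

Fix $t$ with $1\leq t\leq T$. The operator $Z_t\otimes A_t$ commutes with all the projections $\Pi_{x_1,\dots,x_{t-1}}$, and their sum is the identity. The pair $(i_t,j_t)$ is uniformly distributed among all ordered pairs of distinct indices. Hence
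\begin{equation}\label{equation:average}
\binom m2^{-1}\langle\psi,H\psi\rangle
=\mathbb{E}\langle\psi,(Z_t\otimes A_t)\psi\rangle
=\mathbb{E}\langle\psi_{t-1},(Z_t\otimes A_t)\psi_{t-1}\rangle.
\end{equation}

Apply Proposition~\ref{proposition:2.2} with $\varphi=\psi_{t-1}$ and $Z=Z_t$, and call the resulting entropy difference $\delta_t$. Given the indices and the first $t-1$ signs, $\psi_t$ equals $\varphi_\pm$ with probability $q_\pm$. Therefore $\mathbb{E}\,\delta_t=h_{t-1}-h_t$. By \eqref{equation:average} and the concavity of the square root,
\begin{equation}\label{equation:step}
\binom m2^{-1}|\langle\psi,H\psi\rangle|
\leq\sqrt{\mathbb{E}\langle\psi_{t-1},Z_t\psi_{t-1}\rangle^2}+\sqrt{2(h_{t-1}-h_t)}.
\end{equation}

We bound the first term. For a unit vector $\varphi$ and an index $i$, put $z_j=\langle\varphi,Z_{ij}\varphi\rangle$ for $j\neq i$. These are real numbers. Anticommutation gives $(\sum_jz_jZ_{ij})^2=\sum_jz_j^2$, so
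\[
\sum_jz_j^2=\Bigl\langle\varphi,\sum_jz_jZ_{ij}\varphi\Bigr\rangle\leq\Bigl(\sum_jz_j^2\Bigr)^{1/2}.
\]
Thus $\sum_jz_j^2\leq1$. Now condition on the first $t-1$ pairs, the first $t-1$ signs, and $i_t$. This determines $\psi_{t-1}$. The law of those signs depends only on those pairs, so $j_t$ is still uniformly distributed among the $m-2t+1$ unused indices. Since $t\leq T\leq(m+3)/4$, we get
\[
\mathbb{E}\langle\psi_{t-1},Z_t\psi_{t-1}\rangle^2\leq\frac1{m-2t+1}\leq\frac2{m-1}.
\]

For the second term, we have $\sum_{t=1}^T(h_{t-1}-h_t)=h_0-h_T\leq\log N$. So some $t$ satisfies
\[
h_{t-1}-h_t\leq\frac{\log N}{T}\leq\frac{4\log N}{m}.
\]
For this $t$, the right side of \eqref{equation:step} is at most
\[
\frac{\sqrt2+\sqrt{8\log N}}{\sqrt{m-1}}
\leq\sqrt{\frac{2(2+8\log N)}{m-1}}=\theta(m,N).\qedhere
\]
\end{proof}

\begin{example}\label{example:2.3}
The lemma is sharp up to a constant factor at both ends of the range of $N$. First let $N=1$, and let $(A_{ij})$ be a skew-symmetric conference matrix. Its off-diagonal entries are $\pm1$ and its eigenvalues are $\pm\sqrt{-(m-1)}$. An orthogonal change of the $\gamma_i$ brings it to block diagonal form and gives
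\[
\|H\|=\frac m2\sqrt{m-1}=\binom m2\frac1{\sqrt{m-1}}.
\]
Next let $m$ be even and $S=\mathbb{C}^N$ with $N=2^{m/2}$, and let $A_{ij}$ be the complex conjugate of $Z_{ij}$. Each $Z_{ij}\otimes A_{ij}$ fixes $\sum_ae_a\otimes e_a$, so $\|H\|=\binom m2$.
\end{example}

\section{The rank of a nontrivial bundle}\label{section:3}

We now apply Lemma~\ref{lemma:2.1} to curvature. Let $M$ be a closed Riemannian manifold of dimension $m\geq2$, and let $E$ be a bundle of rank $N$ on $M$ with a metric connection. In pointwise estimates, we complexify real bundles. This changes neither $N$ nor $|R|$.

Fix a point, an orthonormal tangent frame $e_1,\dots,e_m$, and a Hermitian Clifford module $S$. Clifford multiplication by $e_j$ is a skew-adjoint operator $c_j$ with $c_j^2=-1$. Put
\[
\mathcal{R}=\sum_{i<j}c_ic_j\otimes R(e_i,e_j).
\]
With $\gamma_j=\sqrt{-1}\,c_j$, we have
\[
c_ic_j\otimes R(e_i,e_j)=Z_{ij}\otimes\sqrt{-1}\,R(e_i,e_j).
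\]
The matrices $\sqrt{-1}\,R(e_i,e_j)$ are Hermitian of norm at most $|R|$. So Lemma~\ref{lemma:2.1} gives
\begin{equation}\label{equation:curvature}
\|\mathcal{R}\|\leq\binom m2\,\theta(m,N)\,|R|.
\end{equation}

Suppose that $M$ is spin. We recall two facts from \cite[Chapters II and III]{LM}. First, the twisted Dirac operator $D_E$ satisfies the Lichnerowicz formula
\[
D_E^2=\nabla^*\nabla+\tfrac14\Sc+\mathcal{R},
\]
where $\Sc$ is the scalar curvature. When $E$ is real, we let $D_E$ be the $C\ell_m$-linear Dirac operator twisted by $E$, which satisfies the same formula. Second, by the Atiyah--Singer theorem, the index of $D_E$ is the pushforward of $[E]$ to $K^{-m}(\mathrm{pt})$ in the complex case with $m$ even, and to $KO^{-m}(\mathrm{pt})$ in the real case. The index vanishes if $\ker D_E=0$.

\begin{proposition}\label{proposition:3.1}
Suppose that $M$ is spin and that
\[
\Sc>2m(m-1)\,\theta(m,N)\,|R|
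\]
at every point. Then $\ker D_E=0$.
\end{proposition}

\begin{proof}
By \eqref{equation:curvature}, the endomorphism $\frac14\Sc+\mathcal{R}$ is positive definite at every point. If $D_Es=0$, then
\[
0=\int_M|\nabla s|^2+\int_M\bigl\langle s,(\tfrac14\Sc+\mathcal{R})s\bigr\rangle,
\]
and hence $s=0$.
\end{proof}

\begin{proposition}\label{proposition:3.2}
Let $E$ be a real or complex bundle of rank $N$ on $S^m$ with $|R|\leq\kappa$. If $E$ is not stably trivial, then
\[
\log N\geq\frac{m-1}{64\kappa^2}-\frac14.
\]
\end{proposition}

\begin{proof}
In the complex case $m$ is even, because $\widetilde K(S^m)=0$ for odd $m$. On $\widetilde K(S^m)$ and $\widetilde{KO}(S^m)$, the pushforward to a point is the suspension isomorphism. The trivial bundle has index zero, since $\Sc>0$. So the index of $D_E$ is nonzero, and $\ker D_E\neq0$.

The unit sphere has $\Sc=m(m-1)$. By Proposition~\ref{proposition:3.1}, we must have $2\kappa\,\theta(m,N)\geq1$. Squaring gives
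\[
16\kappa^2(1+4\log N)\geq m-1,
\]
which is the assertion.
\end{proof}

The estimate \eqref{equation:curvature} also controls the top Chern character, with no assumption on spin structures or scalar curvature.

\begin{proposition}\label{proposition:3.3}
Let $M$ be a closed oriented Riemannian manifold of dimension $2n$, and let $E$ be a complex bundle of rank $N$ on $M$ with a metric connection. Then
\[
\left|\int_M\ch_n(E)\right|\leq\frac N{n!}\left(\frac{n(2n-1)\,\theta(2n,N)}{2\pi}\right)^n\int_M|R|^n.
\]
\end{proposition}

\begin{proof}
At a point, write the $n$th exterior power of the curvature form as
\[
R^n=\Omega\,e^1\wedge\dots\wedge e^{2n},
\]
where $\Omega$ is an $N\times N$ matrix. Expand $\mathcal{R}^n$ in Clifford monomials. A product of $2n$ generators with a repeated index reduces to a shorter monomial. So the coefficient of $c_1\cdots c_{2n}$ in $\mathcal{R}^n$ is $\Omega$.

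In even dimension, every nonempty Clifford monomial has trace zero on $S$. Hence
\[
\tr\Omega=\frac1{\dim S}\tr\bigl((c_1\cdots c_{2n})^{-1}\mathcal{R}^n\bigr),
\]
and so $|\tr\Omega|\leq N\|\mathcal{R}\|^n$. The class $\ch_n(E)$ is represented by $\frac1{n!}\tr\bigl((\sqrt{-1}R/2\pi)^n\bigr)$. The proposition now follows from \eqref{equation:curvature}.
\end{proof}

\section{Bundles of small rank}\label{section:4}

In this section, we pass from Lipschitz maps to bundles and show how to multiply Lipschitz maps without increasing the constant. Throughout, $L\geq1$.

Let $u$ be an $L$-Lipschitz map from $S^m$ to $U(N)$ or $O(N)$. For $a\in S^m$ and $r\geq0$, put
\[
B(ra)=r\begin{pmatrix}0&u(a)^*\\u(a)&0\end{pmatrix},\qquad
\varepsilon=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For $x\in\mathbb{R}^{m+1}$, the matrix $B(x)$ is self-adjoint, anticommutes with $\varepsilon$, and has square $|x|^2$. For $a,b\in S^m$ and $r,s\geq 0$, we have
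\begin{align*}
(B(ra)-B(sb))^2&=(r-s)^2+rs\,(B(a)-B(b))^2,\\
|ra-sb|^2&=(r-s)^2+rs\,|a-b|^2.
\end{align*}
Since $\|B(a)-B(b)\|=\|u(a)-u(b)\|$ and $L\geq1$, it follows that
\begin{equation}\label{equation:cone}
\|B(x)-B(y)\|\leq L|x-y|\qquad(x,y\in\mathbb{R}^{m+1}).
\end{equation}

\begin{proposition}\label{proposition:4.1}
For every $\kappa>L^2/2$, the bundle of rank $N$ on $S^{m+1}$ with clutching function $u$ has a metric connection with $|R|\leq\kappa$.
\end{proposition}

\begin{proof}
For $(x,t)\in S^{m+1}\subset\mathbb{R}^{m+1}\times\mathbb{R}$, put $F(x,t)=B(x)+t\varepsilon$. This is a self-adjoint involution. Since
\[
(F(x,t)-F(y,s))^2=(B(x)-B(y))^2+(t-s)^2,
\]
the map $F$ is $L$-Lipschitz by \eqref{equation:cone}.

Write $x=\sqrt{1-t^2}\,a$. The $+1$-eigenbundle of $F$ is trivialized over $t>-1$ and over $t<1$, respectively, by
\[
\xi\mapsto\bigl(\sqrt{1+t}\,\xi,\ \sqrt{1-t}\,u(a)\xi\bigr),\qquad
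\xi\mapsto\bigl(\sqrt{1+t}\,u(a)^*\xi,\ \sqrt{1-t}\,\xi\bigr).
\]
Its clutching function is therefore $u$.

Let $0<\eta<1$. Average the rotates of $F$ against a smooth probability density supported near the identity of $SO(m+2)$. This gives a smooth, self-adjoint, $L$-Lipschitz map $G$ with $\|G-F\|\leq\eta$. Let $P$ be the projection onto the positive spectral subspace of $G$. The linear homotopy from $F$ to $G$ consists of invertible matrices, so the image of $P$ is isomorphic to the $+1$-eigenbundle of $F$.

Let $G_+\geq1-\eta$ and $G_-\leq-(1-\eta)$ be the restrictions of $G$ to the image and the kernel of $P$. For a unit tangent vector $v$, put $X=P\,dP(v)(1-P)$ and $Y=P\,dG(v)(1-P)$. Differentiating $GP=PG$ gives $G_+X-XG_-=Y$. Hence
\[
X=\int_0^\infty e^{-sG_+}\,Y\,e^{sG_-}\,ds,\qquad\|X\|\leq\frac L{2(1-\eta)}.
\]
Differentiating $P^2=P$ gives $dP(v)=X+X^*$, so $\|dP(v)\|=\|X\|$. The connection $P\circ d$ on the image of $P$ is metric and has curvature
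\[
R(v,w)=P\,[dP(v),dP(w)]\,P.
\]
Thus $|R|\leq L^2/(2(1-\eta)^2)$, which is at most $\kappa$ for small $\eta$.
\end{proof}

\begin{proposition}\label{proposition:4.2}
For $n,n'\geq1$, we have
\[
\nu(n+n',L)\leq2\,\nu(n,L)\,\nu(n',L).
\]
\end{proposition}

\begin{proof}
Let $u\colon S^{2n-1}\to U(N)$ and $u'\colon S^{2n'-1}\to U(N')$ be stably essential and $L$-Lipschitz, with associated matrices $B,\varepsilon$ and $B',\varepsilon'$. Put
\[
B''(x,x')=B(x)\otimes1+\varepsilon\otimes B'(x'),\qquad\varepsilon''=\varepsilon\otimes\varepsilon'.
\]
Then $B''$ is self-adjoint and anticommutes with $\varepsilon''$. Its two summands anticommute, so $B''(x,x')^2=|x|^2+|x'|^2$. For the same reason,
\[
(B''(x,x')-B''(y,y'))^2=(B(x)-B(y))^2\otimes1+1\otimes(B'(x')-B'(y'))^2.
\]
By \eqref{equation:cone}, the map $B''$ is $L$-Lipschitz. On the unit sphere, it carries the $+1$-eigenspace of $\varepsilon''$ isometrically onto the $-1$-eigenspace. Both have dimension $2NN'$, so we obtain an $L$-Lipschitz map
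\[
u''\colon S^{2n+2n'-1}\to U(2NN').
\]

Identify $\pi_{2n-1}(U)$ with the compactly supported $K$-group $K(\mathbb{R}^{2n})$. The class of $u$ is then the difference element defined by $B$, and the graded tensor product $B''$ represents the external product of the classes of $B$ and $B'$ \cite[Part II]{ABS}. By Bott periodicity, the product
\[
K(\mathbb{R}^{2n})\otimes K(\mathbb{R}^{2n'})\to K(\mathbb{R}^{2n+2n'})
\]
is an isomorphism of infinite cyclic groups. Hence $u''$ is stably essential.
\end{proof}

The next proposition and Proposition~\ref{proposition:3.2} together prove Theorems~\ref{theorem:1.2} and~\ref{theorem:1.3}.

\begin{proposition}\label{proposition:4.3}
The following statements hold.
\begin{enumerate}
\item If there is a stably essential $L$-Lipschitz map from $S^m$ to $U(N)$ or $O(N)$, $m\geq1$, then $\log N\geq m/(16L^4)-1/4$.
\item The limit $a(L)$ exists, satisfies $1/(8L^4)\leq a(L)\leq\log2$, and tends to $0$ as $L\to\infty$.
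\item If $\kappa>L^2/2$, then $\limsup_n\frac1n\log N(n,\kappa)\leq a(L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bundle on $S^{m+1}$ clutched by a stably essential map is not stably trivial. By Propositions~\ref{proposition:4.1} and~\ref{proposition:3.2}, we have $\log N\geq m/(64\kappa^2)-1/4$ for every $\kappa>L^2/2$. Letting $\kappa$ decrease to $L^2/2$ proves (1).

The identity map of $S^1=U(1)$ shows that $\nu(1,L)=1$. By Proposition~\ref{proposition:4.2}, the sequence $\log(2\nu(n,L))$ is finite and subadditive. Fekete's lemma shows that $a(L)$ exists and that
\[
a(L)=\inf_{n\geq1}\frac{\log(2\nu(n,L))}{n}.
\]
Taking $n=1$ gives $a(L)\leq\log2$, and (1) with $m=2n-1$ gives $a(L)\geq1/(8L^4)$.

For each $\ell\geq1$, the map $\pi_{2\ell-1}(U(\ell))\to\pi_{2\ell-1}(U)\cong\mathbb{Z}$ is an isomorphism. A smooth representative of a generator is $L_\ell$-Lipschitz for some $L_\ell\geq1$. So
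\[
a(L)\leq\frac{\log(2\ell)}{\ell}\qquad\text{for all } L\geq L_\ell.
\]
Since $\ell$ is arbitrary, this proves (2).

Finally, Proposition~\ref{proposition:4.1} gives $N(n,\kappa)\leq\nu(n,L)$ for $\kappa>L^2/2$, which proves (3).
\end{proof}

\end{document}
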